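\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{theo*}{Theorem}
\newtheorem*{coro*}{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\codim}{\operatorname{codim}}

\title{Fields of invariants of symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the field of invariants of every faithful representation of $\Sp_{2n}(\bC)$, $n\ge 8$, is rational.
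\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $G$ be a linear algebraic group over $\bC$ and $V$ a finite-dimensional representation of $G$. The rationality problem of invariant theory asks whether the field $\bC(V)^G$ is
\begin{itemize}
\item {\em rational}, i.e., purely transcendental over $\bC$, or at least
\item {\em stably rational}, i.e., rational after adjoining finitely many variables;
\end{itemize}
see \cite{Dol}, \cite{CTS} for surveys. For faithful representations of $\SL_n$ and $\Sp_{2n}$ with trivial generic stabilizer, stable rationality is immediate, since torsors under these groups are Zariski locally trivial. The difficulty is to remove the additional variables.

This was accomplished for all representations of $\SL_2$ by Bogomolov and Katsylo \cite{Kat83}, \cite{Kat84}, \cite{BK}. In higher rank, there are results for particular series, such as ternary forms \cite{SB}, \cite{BB} and many representations of $\SL_2\times\SL_2$ \cite{Ma}. For arbitrary generically free representations of classical groups, Bogomolov, B\"ohning, and von Bothmer bounded the number of additional variables by a linear function of the rank \cite{BBB}. We show that for symplectic groups of rank at least $8$ no additional variables are needed.

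\begin{theo*}
Let $V$ be a faithful representation of $G=\Sp_{2n}(\bC)$, with $n\ge 8$. Then $\bC(V)^G$ is rational.
\end{theo*}

There is no assumption on the dimension of $V$, which may be irreducible or not. The theorem does not cover the ranks $2\le n\le 7$, or representations on which the center acts trivially. For the latter, even stable rationality is unknown in general.

Katsylo conjectured that generically free representations of a given group are determined, up to equivariant birationality, by their dimension. This fails for some finite groups, by Reichstein and Youssin \cite{RY}. It holds for the groups considered here:

\begin{coro*}
Every generically free representation $V$ of $G=\Sp_{2n}(\bC)$, with $n\ge 8$, is equivariantly birational to
$$
G\times \bA^{\dim V-\dim G},
$$
where $G$ acts on itself by translations and trivially on the affine space.
\end{coro*}

Section~\ref{sect:tools} collects tools. The main argument is in Section~\ref{sect:moment}, which treats irreducible representations given by tensors of odd degree at least $5$. Such a representation is symplectic, and its moment map reduces the problem to an action of
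$$
H=\SL_2^n\rtimes \fS_n
$$
on an intersection of quadrics. We show that the quadrics are affine-linear along a large linear subspace, as in Shepherd-Barron's method of covariants \cite{SB}. This subspace is not $H$-stable. However, it is $\fS_n$-stable, and this suffices, because every $H$-torsor over a field reduces to $\fS_n$. The necessary rank estimates depend only on a few weights shared by all these representations, and are therefore uniform.

In Section~\ref{sect:cubic}, we treat tensors of degree $3$, by letting the symplectic form vary. In Section~\ref{sect:red}, we pass to reducible representations and complete the proofs.

\section{Rational quotients}
\label{sect:tools}

\subsection*{Terminology}
An action is {\em generically free} if the stabilizer of a general point is trivial. We write $\sim_\Gamma$ for $\Gamma$-equivariant birationality. An {\em affine bundle} is a torsor under a vector bundle.

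Let $(E,\omega)$ be a symplectic space with symplectic basis $e_1,f_1,\ldots,e_n,f_n$. Put $G=\Sp(E)$, with Lie algebra $\fg$ and diagonal torus $T$. The weights of $e_i$ and $f_i$ are $\eps_i$ and $-\eps_i$, and $x_\alpha$ denotes a root vector for the root $\alpha$. The irreducible representations $V_\lambda$ of $G$ are indexed by partitions $\lambda$ with at most $n$ parts. The element $-1$ acts on $V_\lambda$ by $(-1)^{|\lambda|}$. Thus a representation is faithful if and only if it contains some $V_\lambda$ with $|\lambda|$ odd.

\subsection*{Classical tools}
We use the following facts about a linear algebraic group $\Gamma$, see \cite{Dol}, \cite{CTS}.
\begin{itemize}
\item {\em No-name Lemma.} If $\Gamma$ acts generically freely on $X$, then every equivariant vector bundle or affine bundle of rank $r$ is isomorphic, over an invariant dense open subset, to $X\times \bA^r$, where $\Gamma$ acts trivially on $\bA^r$.
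\item {\em Slices.} Let $X$ be irreducible and $X\to \Gamma/\Gamma'$ an equivariant morphism, with fiber $Z$ over the base point. Then $\Gamma'$ permutes the components of $Z$ transitively. If $Z$ is irreducible, then $\bC(X)^\Gamma=\bC(Z)^{\Gamma'}$.
\item {\em Miyata's theorem} \cite{Mi}. A group of affine transformations of $K^m$ with triangular linear parts has a field of invariants which is rational over the field $K$.
\item {\em Special groups.} Torsors under $\GL_m$, $\SL_m$, and $\Sp_{2m}$ over a field are trivial.
\end{itemize}

The next lemma is a version of the filtration argument used in \cite{BBB}.

\begin{lemm}
\label{lemm:filt}
Let $P=R\ltimes N$, with $N$ unipotent and $R=\GL_m$ or $\Sp_{2m}$, and let $B\subset R$ be a Borel subgroup. Let $M'\subset M$ be representations of $P$ such that
\begin{itemize}
\item the stabilizer of a general point of $\bar M=M/M'$ is contained in $N$,
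\item $\dim M'\ge \dim N+\dim R/B$.
\end{itemize}
Then $\bC(M)^P$ is rational.
\end{lemm}

\begin{proof}
Put $K=\bC(\bar M)^P$. The generic fiber $O$ of the rational quotient map of $\bar M$ is a homogeneous space under $P_K$, and $O/N$ is an $R$-torsor. This torsor has a $K$-point, and so does every homogeneous space under $N_K$. Hence $O=P_K/S$, for some $K$-subgroup $S\subseteq N_K$. It follows that
$$
\bC(\bar M)^{BN}=K(B\backslash R)
$$
is rational over $K$, of transcendence degree $\dim R/B$. By Miyata's theorem, this field is rational over $\bC$.

On the other hand, $\bC(M)^P=K(F)^S$, where $F$ is the fiber of $M_K\to\bar M_K$ over the base point of $O$. It is an affine space on which $S$ acts by affine transformations. Again by Miyata's theorem, $K(F)^S$ is rational over $K$. Its transcendence degree is at least $\dim M'-\dim N\ge\dim R/B$, so it is rational over $\bC$.
\end{proof}

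\subsection*{Weights}
Let $\Omega_s$ be the set of weights with exactly $s$ nonzero coordinates, each equal to $\pm1$. This is the Weyl group orbit of $\eps_1+\cdots+\eps_s$. We record two standard facts:
\begin{itemize}
\item[{\bf (W1)}] If $s\le \min(|\lambda|,n)$ and $s\equiv|\lambda| \pmod 2$, then all elements of $\Omega_s$ are weights of $V_\lambda$.
\item[{\bf (W2)}] If $\nu$ and $\nu+\alpha$ are weights of a representation $W$, then the map $x_\alpha\colon W_\nu\to W_{\nu+\alpha}$ is nonzero.
\end{itemize}
The first holds because $\lambda$ dominates $\eps_1+\cdots+\eps_s$. The second holds because, by $\mathfrak{sl}_2$-theory, this map is injective or surjective.

\begin{lemm}
\label{lemm:fixed}
Let $W$ be a representation of $\Sp_{2k}$, $k\ge2$, whose weights include $\Omega_s$ for all $s$ in a set $I\subseteq\{1,\ldots,k\}$. Then every noncentral element $g$ satisfies
$$
\codim W^g\ge \sum_{s\in I}2^{s-1}\binom{k-2}{s-1}.
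$$
\end{lemm}

\begin{proof}
Let $\rho$ be the right side. Every root $\alpha$ is a difference of two elements of $\{\pm\eps_i,\pm\eps_j\}$, for some $i\neq j$. Add to both of them an element of $\Omega_{s-1}$ supported away from $i,j$. This gives $\rho$ disjoint pairs $\{\nu,\nu+\alpha\}$ of weights of $W$.

Let $g=g_sg_u$ be the Jordan decomposition, so that $W^g=W^{g_s}\cap W^{g_u}$. If $g_s$ is noncentral, we may assume that it is diagonal, with $\alpha(g_s)\ne1$ for some root $\alpha$. Then at least one weight in each pair is nontrivial on $g_s$.

Otherwise $g_u\ne1$, and we may assume that $\xi=\log g_u$ is a sum of positive root vectors. The closure of the torus orbit of $[\xi]$ contains some $[x_\alpha]$. By semicontinuity and {\bf (W2)}, the rank of $\xi$ on $W$ is at least $\rho$.
\end{proof}

\section{Moment maps}
\label{sect:moment}

In this section we prove

\begin{prop}
\label{prop:main}
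Let $n\ge8$ and $V=V_\lambda$, with $|\lambda|\ge5$ odd. Then $G$ acts generically freely on $V$, and $\bC(V)^G$ is rational.
\end{prop}

\subsection*{Terminology}
By {\bf (W1)}, the weights of $V$ include $\Omega_1$, $\Omega_3$, and $\Omega_5$. Put
$$
c=\binom{n-2}{4},\qquad d=\binom n2.
$$
For $n=8$ we have $c=15$ and $d=28$, and $c/d$ increases with $n$. Thus
\begin{equation}
\label{eqn:cd}
2c\ge d.
\end{equation}

Let $H=H^\circ\rtimes\fS_n$, with $H^\circ=\SL_2^n$, be the stabilizer in $G$ of the unordered collection of planes $\langle e_i,f_i\rangle$. Here $\fS_n$ permutes the pairs $(e_i,f_i)$. We have an $H$-invariant orthogonal decomposition
$$
\fg=\fh\oplus\fm,
$$
where $\fh$ is the Lie algebra of $H$ and $\fm$ is the sum of the root spaces for $\pm\eps_i\pm\eps_j$, $i\neq j$. The {\em degree} of a weight is the sum of its coordinates. The graded pieces $\fm_{2},\fm_0,\fm_{-2}$ have dimensions $d,2d,d$, respectively.

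Since $|\lambda|$ is odd, $V$ carries an invariant symplectic form $\beta$. The moment map
$$
\mu\colon V\to\fg^*\simeq\fg,\qquad \mu(v)(\xi)=\beta(\xi v,v),
$$
is equivariant, with differential $d\mu_v(w)(\xi)=2\beta(\xi v,w)$. It is therefore smooth at points with finite stabilizer. Put
$$
Z=\mu^{-1}(\fh)=\{v\in V \mid \beta(\xi v,v)=0 \text{ for all }\xi\in\fm\}.
$$

Finally, write
$$
V=V'\oplus V'',
$$
where $V'$ is the sum of the weight spaces whose weights have exactly one odd coordinate, and $V''$ is the sum of the others. The parities of the coordinates of a weight record the action of the center of $H^\circ$. Hence both summands are $H$-stable.

\subsection*{A generically free summand}

\begin{lemm}
\label{lemm:free}
The group $H$ acts generically freely on $V'$.
\end{lemm}

\begin{proof}
Put $k=\dim V_{\eps_1}$. Since $\eps_1$ is the smallest dominant weight of $V$, its multiplicity is the largest one. For $n\ge4$, the only nontrivial irreducible representation of $G$ with one-dimensional weight spaces is $E$, by \cite[Theorem 4.6.3]{Ho}. Thus $k\ge2$.

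A nontrivial stabilizer contains a nontrivial unipotent element or an element of prime order. Such elements form countably many conjugacy classes, and the locus of points with nontrivial stabilizer is constructible. It suffices to show that, for each class, the union of the fixed spaces is not dense in $V'$.

Let $h\in H^\circ$ be unipotent, nontrivial in $t\ge1$ factors. We may assume that $\log h=x_{2\eps_1}+\cdots+x_{2\eps_t}$. The block of $\log h$ from $\bigoplus_{i\le t}V_{-\eps_i}$ to $\bigoplus_{i\le t}V_{\eps_i}$ is an isomorphism, so the fixed space has codimension at least $2t$. This space depends only on the line spanned by $\log h$, and the conjugates of this line form a family of dimension $2t-1$.

Now let $h$ have prime order $p$, and let $q$ be the number of $p$-cycles of its image in $\fS_n$. After conjugation, $h$ acts by a pure permutation on the planes that it moves, and diagonally on the others. Assume that it is nonscalar on $t$ of the latter. Its conjugacy class has dimension
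$$
3(p-1)q+2t.
$$
We estimate the codimension of its fixed space in $\bigoplus_i (V_{\eps_i}\oplus V_{-\eps_i})\subseteq V'$.

If $q=0$, then $h\in T$, and the codimension is at least $2k\max(t,1)>2t$. If $q\ge1$, the moved indices contribute $2k(p-1)q$. For each of the $t$ nonscalar indices $i$, write $h=h_ih'$, where $h_i=\mathrm{diag}(\tau,\tau^{-1})$ lies in the $i$-th factor $\SL_2$ and $h'$ centralizes this factor. Identifying $V_{-\eps_i}$ with $V_{\eps_i}$ via $x_{2\eps_i}$, we see that $h$ acts on these spaces as $\tau^{-1}h'$ and $\tau h'$. Since $\tau\ne\tau^{-1}$, the index $i$ contributes at least $k$. The total is at least $4(p-1)q+2t$, which exceeds the dimension of the class.
\end{proof}

\subsection*{Solving the quadratic equations}
Let $L\subset V''$ be the sum of the weight spaces $V_\nu$, over all $\nu\in\Omega_5$ with at most one negative coordinate. It is stable under $T$ and $\fS_n$. Its weights have degree at least $3$, whereas roots have degree at least $-2$. Therefore $\beta(\fg L,L)=0$, and
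\begin{equation}
\label{eqn:affine}
\mu(v+l)(\xi)=\mu(v)(\xi)+2\beta(\xi v,l),\qquad l\in L.
\end{equation}
The last term depends only on the class of $v$ in $V/L$.

\begin{lemm}
\label{lemm:rank}
For general $v\in V$, the linear map
$$
L\to\fm^*,\qquad l\mapsto\bigl(\xi\mapsto\beta(\xi v,l)\bigr),
$$
is surjective.
\end{lemm}

\begin{proof}
Surjectivity fails if and only if $v\in(\xi L)^\perp$ for some nonzero $\xi\in\fm$. We stratify $\bP(\fm)$ by the lowest degree $j$ in which $\xi$ has a nonzero component. For $j=2,0,-2$, the strata have dimensions
$$
d-1,\qquad 3d-1,\qquad 4d-1.
$$
It suffices to show that, on each stratum, $\dim\xi L$ exceeds the dimension of the stratum.

The closure of the $T$-orbit of $[\xi]$ contains $[x_\alpha]$, for a root $\alpha$ of $\fm_j$. Since $L$ is $T$-stable, $\dim \xi L\ge\dim x_\alpha L$. By {\bf (W2)}, the right side is at least the number of weights $\nu$ of $L$ with $\nu+\alpha\in\Omega_5$.

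Using $\fS_n$, we may assume that $\alpha$ is as in the table below. Let $\nu'$ run through the elements of $\Omega_4$ supported on $\{3,\ldots,n\}$. Of these, $c$ have no negative coordinate, and $5c$ have at most one. We find the following weights of $L$:
$$
\begin{array}{r|c|c|c}
j&\alpha&\nu&\text{number}\\ \hline
2&\eps_1+\eps_2&-\eps_1+\nu',\quad -\eps_2+\nu'&c+c\\
0&\eps_1-\eps_2&-\eps_1+\nu',\quad \eps_2+\nu'&c+5c\\
-2&-\eps_1-\eps_2&\eps_1+\nu',\quad \eps_2+\nu'&5c+5c
\end{array}
$$
By \eqref{eqn:cd}, these numbers are at least $d$, $3d$, and $5d$.
\end{proof}

Let $U\subset V/L$ be the dense open subset on which the map of Lemma~\ref{lemm:rank} is surjective, and let $Z_U\subset Z$ be its preimage. By \eqref{eqn:affine},
\begin{equation}
\label{eqn:bundle}
Z_U\to U
\end{equation}
is an $\fS_n$-equivariant affine bundle, of rank $\dim L-4d$. The closure $\bar Z$ of $Z_U$ is an irreducible component of $Z$, of codimension $4d$ in $V$. It is stable under $\fS_n$ and under the connected group $H^\circ$, hence under $H$.

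\begin{lemm}
\label{lemm:slice}
The group $G$ acts generically freely on $V$, and
$$
\bC(V)^G=\bC(\bar Z)^H.
$$
\end{lemm}

\begin{proof}
The element $-1$ fixes only the origin. By Lemma~\ref{lemm:fixed}, with $I=\{3,5\}$, the fixed space of a noncentral element has codimension at least
$$
16c+4\binom{n-2}{2}>8d+3n=\dim G+4d.
$$
Thus the locus of points with nontrivial stabilizer has codimension greater than $4d$. In particular, it does not contain $Z_U$, and $\mu$ is smooth at some point of $Z_U$. By base change, $Z_U\to\fh$ is smooth at that point, hence dominant. Consequently, $Z_U$ meets the open set $V^{rs}\subset V$ on which $\mu$ is regular semisimple.

A regular semisimple element of $\fg$ has $2n$ distinct eigenvalues $\pm a_i$. Pairing the eigenlines for opposite eigenvalues gives an unordered decomposition of $E$ into orthogonal symplectic planes. We obtain an equivariant morphism $V^{rs}\to G/H$, with fiber $Z\cap V^{rs}$. The components of this fiber are permuted transitively by $H$, and the component $\bar Z\cap V^{rs}$ is $H$-stable. It is therefore the whole fiber.
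\end{proof}

\subsection*{Descent}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $X$ be a rational quotient of $V'$ by $H^\circ$. By Lemma~\ref{lemm:free}, the group $\fS_n$ acts faithfully on $X$, and $V'\dashrightarrow X$ is generically an $H^\circ$-torsor. Put
$$
K=\bC(X)^{\fS_n}=\bC(V')^H.
$$

\medskip\noindent
{\bf Step 1.}
The $\fS_n$-equivariant rational sections
$$
\sigma\colon X\dashrightarrow V'
$$
are the $K$-points of a torsor under the twist of $\SL_2^n$ by $\bC(X)/K$. This twist is the Weil restriction $\mathrm R_{A/K}(\SL_2)$, for an \'etale $K$-algebra $A$ of degree $n$. By Shapiro's lemma, the torsor is trivial. The group is rational, so the $K$-points are Zariski dense. Thus we may choose $\sigma$ so that it sends the generic point of $X$ into the image of $U$ under the projection
$$
V/L=V'\oplus V''/L\to V'.
$$

\medskip\noindent
{\bf Step 2.}
The section $\sigma$ identifies $V'$ birationally with $H^\circ\times X$. Since $\bar Z$ is irreducible and dominates $V'$, the pullback $\sigma^*\bar Z$, taken over a small open subset of $X$, is irreducible. It is a rational quotient of $\bar Z$ by $H^\circ$, compatibly with the action of $\fS_n$.

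By the choice of $\sigma$, the open subset $\sigma^*Z_U$ is nonempty. By \eqref{eqn:bundle}, it is an $\fS_n$-equivariant affine bundle over an open subset of $X\times V''/L$. Two applications of the No-name Lemma give
$$
\sigma^*\bar Z\sim_{\fS_n}X\times\bA^r,\qquad r=\dim V''-4d.
$$
With Lemma~\ref{lemm:slice}, this shows that $\bC(V)^G=K(t_1,\ldots,t_r)$.

\medskip\noindent
{\bf Step 3.}
The group $H$ acts generically freely on $E\oplus E$, which is the space of $n$-tuples of $2\times2$-matrices. The invariant field consists of the symmetric functions of the $n$ determinants, and is rational. Applying the No-name Lemma to both projections of $V'\oplus(E\oplus E)$, we find that $K(t_1,\ldots,t_{4n})$ is rational. Finally,
$$
r\ge|\Omega_5|-4d=32\binom n5-4d\ge4n. \qedhere
$$
\end{proof}

\section{Cubic tensors}
\label{sect:cubic}

When $|\lambda|=3$, the weights in $\Omega_5$ are not available. We use instead a double fibration, in the manner of \cite{BK}. Let $S_\lambda$ be the Schur functor. We need the following case of the classification of generic stabilizers \cite{GL}:
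\begin{itemize}
\item[$(\ast)$] For $|\lambda|=3$ and $m\ge10$, the group $\PGL_m$ acts generically freely on $\bP(S_\lambda\bC^m)$.
\end{itemize}
Thus the stabilizer in $\GL_m$ of a general point of $S_\lambda\bC^m$ is the group $C_3$ of scalar cube roots of unity.

\begin{lemm}
\label{lemm:three}
Let $n\ge8$ and $|\lambda|=3$. Then $\GL(E)$ acts generically freely on $S_\lambda E\oplus E^{3}$, and the field of invariants is rational.
\end{lemm}

\begin{proof}
Generic freeness follows from $(\ast)$. Taking a slice over two linearly independent vectors, we replace $\GL(E)$ by their stabilizer
$$
P=\GL_m\ltimes N,\qquad m=2n-2,\quad \dim N=2m,
$$
acting on $M=S_\lambda E\oplus E$. Let $\bar E$ be the quotient of $E$ by these two vectors. By $(\ast)$, the group $\GL_m=\GL(\bar E)$ acts generically freely on $\bar M=S_\lambda\bar E\oplus\bar E$.

Every sum of three distinct weights of the standard representation of $\GL(E)$ is a weight of $S_\lambda E$. Hence the kernel of $M\to\bar M$ has dimension at least
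$$
2\binom m2\ge 2m+\binom m2,
$$
and Lemma~\ref{lemm:filt} applies.
\end{proof}

\begin{prop}
\label{prop:cubic}
Let $n\ge8$ and $|\lambda|=3$. Then $G$ acts generically freely on $V_\lambda$, and $\bC(V_\lambda)^G$ is rational.
\end{prop}

\begin{proof}
It is equivalent to prove both statements for the action of $\GL(E)$ on
$$
Y=\GL(E)\times^GV_\lambda.
$$
We claim that $Y$ is equivariantly birational to a subbundle $\mathcal Y$ of the trivial bundle with fiber $\wedge^2E^*$, over an open subset of $S_\lambda E$, with
$$
\operatorname{rk}\mathcal Y\ge\binom{2n}2-2n\ge 6n.
$$
This is clear for $\lambda=(3)$, since then $V_\lambda=S_\lambda E$.

For $\lambda=(2,1)$ or $(1,1,1)$, embed $S_\lambda E$ into $\wedge^2E\otimes E$, and view its elements as linear maps $t\colon\wedge^2E^*\to E$. Then $V_\lambda$ is defined by $t(\omega)=0$, and
$$
Y=\{(t,\eta)\in S_\lambda E\times\wedge^2E^*\mid \eta\text{ nondegenerate},\ t(\eta)=0\}.
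$$
Over the open set of surjective maps $t$, the kernels form a vector bundle. The claim follows once we know that some $t\in V_\lambda$ is surjective.

If $t$ is not surjective, then $(1\otimes\varphi)(t)=0$ for some nonzero $\varphi\in E^*$. Up to $G$, we may assume that $\varphi$ is the coordinate dual to $e_1$. The space $V_\lambda$ contains $S_\lambda W$, for every isotropic subspace $W=\langle e_1,x,y\rangle$ spanned by three basis vectors, and $(1\otimes\varphi)(S_\lambda W)$ contains $x\wedge y$. Thus $\varphi$ imposes at least $4\binom{n-1}2\ge 2n$ linear conditions on $t\in V_\lambda$. Since $[\varphi]$ varies in $\bP^{2n-1}$, a general $t\in V_\lambda$ is surjective. This proves the claim.

The group $C_3$ acts on $\wedge^2E^*$ and on $E$ by the same character. Therefore $\mathcal Hom(\mathcal Y,E^3)$ is an equivariant bundle for $\GL(E)/C_3$, which acts generically freely on the base. By the No-name Lemma, this bundle has an invariant rational section whose general value is surjective. The resulting map
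$$
\mathcal Y\dashrightarrow S_\lambda E\oplus E^3
$$
is generically an equivariant affine bundle. We conclude by Lemma~\ref{lemm:three} and the No-name Lemma.
\end{proof}

\section{Reducible representations}
\label{sect:red}

It remains to consider representations containing $E$. Apart from $E$, the irreducible representations with $|\lambda|\le2$ are the trivial one, $\fg$, and the space $\wedge^2_0E$ of traceless self-adjoint operators on $E$.

\subsection*{Small summands}

\begin{lemm}
\label{lemm:small}
Let $n\ge1$, and assume that $V$ satisfies one of the following:
\begin{enumerate}
\item $V$ contains $E\oplus\wedge^2_0E$,
\item $V$ contains $E\oplus\fg$,
\item $V$ is a sum of copies of $E$ and trivial representations.
\end{enumerate}
Then $\bC(V)^G$ is rational.
\end{lemm}

\begin{proof}
(1) Write $V=E\oplus\wedge^2_0E\oplus W$. For general $(x,A)$, the vectors $x,Ax,\ldots,A^{n-1}x$ are linearly independent and mutually orthogonal. They define a complete isotropic flag. The fiber of this map over a flag $F_\bullet$ is open in the linear space
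$$
\{(x,A)\mid x\in F_1,\ AF_i\subseteq F_{i+1}\text{ for }i<n\}\oplus W.
$$
This is a representation of a Borel subgroup, so Miyata's theorem applies.

(2) Write $V=E\oplus\fg\oplus W$. For general $(x,\xi)$ we have $\omega(x,\xi x)\ne0$. Pairs consisting of a vector and a line not orthogonal to it form the homogeneous space $G/\Sp(E')$, where $E'=\langle e_1,f_1\rangle^\perp$. The fiber of $(x,\xi,w)\mapsto(x,[\xi x])$ over $(e_1,[f_1])$ is open in
$$
\{\xi\in\fg\mid \xi e_1\in\bC f_1\}\oplus W\simeq E'\oplus\mathfrak{sp}(E')\oplus\bC^2\oplus W.
$$
We conclude by induction on $n$, which ends with the trivial group.

(3) If $E$ occurs at most once, the statement is clear, since $G$ has a dense orbit in $E$. Otherwise, write $V=E\oplus E\oplus W$ and use $(x,y,w)\mapsto(x,[y])$. The fiber is open in $\bC\oplus W$, a sum of copies of $E'$ and trivial representations of $\Sp(E')$. Again, induction applies.
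\end{proof}

\subsection*{Large summands}

\begin{lemm}
\label{lemm:large}
Let $n\ge8$, and assume that $V$ contains $E\oplus V_\lambda$, with $|\lambda|\ge4$ even. Then $\bC(V)^G$ is rational.
\end{lemm}

\begin{proof}
Write $V=E\oplus M$, with $M=V_\lambda\oplus W$. Then $\bC(V)^G=\bC(M)^P$, where $P=R\ltimes N$ is the stabilizer of $e_1$ and $R=\Sp_{2n-2}$. In the notation of Lemma~\ref{lemm:filt},
$$
\dim P=2n^2-n,\qquad \dim N+\dim R/B=(2n-1)+(n-1)^2=n^2.
$$
Let $M'$ be the sum of $W$ and of the weight spaces of $V_\lambda$ whose weights have positive first coordinate. It is $P$-stable. By {\bf (W1)}, the weights of $V_\lambda$ include $\Omega_2$ and $\Omega_4$. Hence
$$
\dim M'\ge 8\binom{n-1}3\ge n^2.
$$
Moreover, the weights of $R$ on $\bar M=M/M'$ include the sets $\Omega_2,\Omega_3,\Omega_4$ for $R$.

By Lemma~\ref{lemm:fixed}, the fixed space in $\bar M$ of a noncentral element of $R$ has codimension at least
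$$
2(n-3)+4\binom{n-3}2+8\binom{n-3}3>2n^2-n.
$$
Indeed, for $n=8$ this reads $130>120$, and the difference increases with $n$. For $-1\in R$, the codimension is at least $8\binom{n-1}3>2n^2-n$.

The group $N$ acts trivially on the graded pieces of the filtration of $\bar M$ by the first coordinate of the weights. The same bounds therefore hold for all elements of $P\setminus N$. They exceed $\dim P$, so the stabilizer of a general point of $\bar M$ lies in $N$. Lemma~\ref{lemm:filt} applies.
\end{proof}

\subsection*{Conclusion}

\begin{proof}[Proof of the Theorem]
If $V$ contains $V_\lambda$ with $|\lambda|\ge3$ odd, apply Proposition~\ref{prop:main} or \ref{prop:cubic} to $V_\lambda$, and the No-name Lemma to the projection $V\to V_\lambda$.

Otherwise, $V$ contains $E$, since it is faithful. If it also contains $V_\lambda$ with $|\lambda|\ge4$ even, apply Lemma~\ref{lemm:large}. In the remaining case, all summands of $V$ have $|\lambda|\le2$, and Lemma~\ref{lemm:small} applies.
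\end{proof}

\begin{proof}[Proof of the Corollary]
A generically free representation is faithful, and is generically a $G$-torsor over its rational quotient. The torsor is generically trivial because $G$ is special, and the quotient is rational by the Theorem.
\end{proof}

\begin{rema}
The assumption $n\ge8$ is needed for \eqref{eqn:cd} and for the count in Lemma~\ref{lemm:large}. Both ignore weight multiplicities, and we do not claim that the bound is optimal.
\end{rema}

\begin{thebibliography}{BBvB12}

\bibitem[BBvB12]{BBB}
F.~Bogomolov, Chr.~B\"ohning, and H.-Chr.~Graf von Bothmer.
Linear bounds for levels of stable rationality.
{\em Cent. Eur. J. Math.}, 10:466--520, 2012.

\bibitem[BK85]{BK}
F.~Bogomolov and P.~Katsylo.
Rationality of some quotient varieties.
{\em Mat. Sb.}, 126(168):584--589, 1985.

\bibitem[BvB10]{BB}
Chr.~B\"ohning and H.-Chr.~Graf von Bothmer.
Rationality of the moduli spaces of plane curves of sufficiently large degree.
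{\em Invent. Math.}, 179:159--173, 2010.

\bibitem[CTS07]{CTS}
J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc.
The rationality problem for fields of invariants under linear algebraic groups (with special regards to the Brauer group).
In {\em Algebraic groups and homogeneous spaces}, pages 113--186. Tata Inst. Fund. Res., 2007.

\bibitem[Dol87]{Dol}
I.~Dolgachev.
Rationality of fields of invariants.
In {\em Algebraic geometry, Bowdoin 1985}, Proc. Sympos. Pure Math. 46, Part 2, pages 3--16. Amer. Math. Soc., 1987.

\bibitem[GL24]{GL}
R.~Guralnick and R.~Lawther.
Generic stabilizers in actions of simple algebraic groups.
{\em Mem. Amer. Math. Soc.}, 300, 2024.

\bibitem[How95]{Ho}
R.~Howe.
Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond.
In {\em The Schur lectures (1992)}, Israel Math. Conf. Proc. 8, pages 1--182, 1995.

\bibitem[Kat83]{Kat83}
P.~Katsylo.
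Rationality of the orbit spaces of irreducible representations of the group $\SL_2$.
{\em Izv. Akad. Nauk SSSR Ser. Mat.}, 47:26--36, 1983.

\bibitem[Kat84]{Kat84}
P.~Katsylo.
Rationality of fields of invariants of reducible representations of the group $\SL_2$.
{\em Vestnik Moskov. Univ. Ser. I Mat. Mekh.}, (5):77--79, 1984.

\bibitem[Ma13]{Ma}
S.~Ma.
Rationality of fields of invariants for some representations of $\SL_2\times\SL_2$.
{\em Compos. Math.}, 149:1225--1234, 2013.

\bibitem[Miy71]{Mi}
T.~Miyata.
Invariants of certain groups.~I.
{\em Nagoya Math. J.}, 41:69--73, 1971.

\bibitem[RY02]{RY}
Z.~Reichstein and B.~Youssin.
A birational invariant for algebraic group actions.
{\em Pacific J. Math.}, 204:223--246, 2002.

\bibitem[SB88]{SB}
N.~Shepherd-Barron.
The rationality of some moduli spaces of plane curves.
{\em Compositio Math.}, 67:51--88, 1988.

\end{thebibliography}

\end{document}
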